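# Diffusion for a quantum particle coupled to phonons in $d\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a heavy lattice particle, weakly coupled to thermal Bose fields, diffuses at fixed coupling. De Roeck and Kupiainen proved this when the field correlations decay, uniformly in space, faster than $t^{-5/4}$ (equal temperatures) or $t^{-3/2}$ (unequal temperatures). We need only decay $t^{-1-\alpha}$, for some $\alpha>0$, inside an arbitrarily narrow space-time cone, together with integrability along slow trajectories. The temperatures are arbitrary. This settles the case of linear dispersion in $d=3$, which was left open, and also covers linear dispersion in $d=2$. The convergence to a Gaussian holds in weighted total variation.

## 1 Introduction

Few Hamiltonian systems are known to diffuse for all times at fixed coupling. One of them is the model of De Roeck and Fröhlich [2] and De Roeck and Kupiainen [1],
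$$H=H_{\rm S}+H_{\rm E}+\lambda H_I .$$
It describes a lattice particle with mass of order $\lambda^{-2}$ and finitely many internal levels, coupled linearly to free Bose fields at inverse temperatures $\beta_1,\beta_2$. The fields enter only through their correlation function $\zeta(x,t)$. The strongest result we know of is that of [1], which assumes
$$\int_0^\infty (1+t)^\alpha\sup_x|\zeta(x,t)|\,dt<\infty,\qquad \alpha>\tfrac14\ \text{ if }\beta_1=\beta_2,\quad \alpha>\tfrac12\ \text{ otherwise}. \tag{1.1}$$
This fails for photons or sound waves in $d=3$, where $\zeta$ is of size $1/t$ on the light cone. That case is posed as an open problem in [1].

Our theorem contains both diffusion theorems of [1] and goes further in four ways.

- The supremum over all $x$ need not be integrable. In one of our examples it decays like $t^{-1/2}$.
- Any power $t^{-1-\alpha}$ with $\alpha>0$ suffices inside the cone.
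- Equal and unequal temperatures are treated under the same hypothesis.
- The position law converges in total variation, with an exponential weight.

The proof is an inductive expansion in irreducible diagrams. We keep the large mass and the internal levels of [1, 2]; removing them remains open.

## 2 The model

### 2.1 Dynamics

The particle space is $\mathscr H_{\rm S}=\mathscr S\otimes l^2(\mathbb Z^d)$, with $2\le\dim\mathscr S<\infty$, and
$$H_{\rm S}=H_{\rm spin}-\lambda^2m_{\rm p}^{-1}\Delta,\qquad H_I=\sum_xW_x\otimes\Phi(x),\qquad W_x=W\otimes|x\rangle\langle x| .$$
Here $\Delta$ is the lattice Laplacian, $m_{\rm p}>0$, and $H_{\rm spin},W$ are Hermitian matrices. The field $\Phi$ is a sum of two free Bose fields with dispersion laws $\omega_j$ and form factors $\phi_j$, one of which may vanish. Its Hamiltonian is $H_{\rm E}$.

### 2.2 States and thermodynamic limit

The initial state is the product of the two free thermal states and a density matrix $\rho_{\rm S}$ whose kernel has finite support. As in [1], the model is first defined on a finite torus. We assume that the field correlations $\langle\Phi(x,t)\Phi(0,0)\rangle$ converge, locally uniformly, to the bounded function
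$$\zeta(x,t)=\sum_{j}\int_{\mathbb T^d}dq\,|\phi_j(q)|^2\Big(\frac{e^{i(qx+\omega_j t)}}{e^{\beta_j\omega_j}-1}+\frac{e^{-i(qx+\omega_j t)}}{1-e^{-\beta_j\omega_j}}\Big).$$
The reduced state $\rho_{{\rm S},t}$ in infinite volume is then given by the Dyson series recalled in Section 3.1. The position law is $\mathbb P_t(x)=\operatorname{tr}\rho_{{\rm S},t}(x,x)$, where $\operatorname{tr}$ is the trace on $\mathscr S$.

### 2.3 Results

Define
$$\varrho(R,\tau)=\sup\int_E|\zeta(y(t),t)|\,dt .$$
The supremum is over measurable $E\subset[\tau,\infty)$ and measurable $y:E\to\mathbb Z^d$ with $|y(t)-y(t')|\le R+|t-t'|/\tau$.

**Assumption A (Decay).**

1. For some $v>0$, the function $h(t)=\sup_{|x|\le vt}|\zeta(x,t)|$ satisfies one of the following:
   - (i) $h(t)\le C(1+t)^{-1-\alpha}$ for some $\alpha>0$;
   - (ii) $\int_0^\infty(1+t)^\alpha h(t)\,dt<\infty$ for some $\alpha>1/4$.
2. For every $R$, $\varrho(R,\tau)\to0$ as $\tau\to\infty$.

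Part 2 is automatic if $\sup_x|\zeta(x,t)|$ is integrable. Hence (1.1) implies Assumption A.

**Assumption B (Symmetries).** $\zeta(Ox,t)=\zeta(x,t)$ for all orthogonal maps $O$ preserving $\mathbb Z^d$.

Put $\zeta_\varepsilon(x)=\int_{\mathbb R}e^{-i\varepsilon t}\zeta(x,t)\,dt$.

**Assumption C (Fermi Golden Rule).** The eigenvalues $e$ of $H_{\rm spin}$, and their nonzero differences $\varepsilon$, are nondegenerate. One has $\zeta_0\equiv0$, and $\zeta_\varepsilon(x)\to0$ as $x\to\infty$ for each such $\varepsilon$. The Markov chain with rates $|W_{e'e}|^2\zeta_{e'-e}(0)$ for $e\to e'$ is irreducible.

Assumptions B and C follow from the assumptions with the same names in [1]. The following examples are verified in the Appendix.

*Example 1 (linear dispersion, $d\ge2$).* Let $\omega_j(q)=|q|$ and $|\phi_j(q)|^2=|q|^s\chi(|q|)$. Here $s>2-d$, and $\chi\ge0$ is smooth with support in $[0,\pi)$. Take two levels with spacing $\varepsilon$, where $\chi(\varepsilon)>0$, and $W=\sigma_x$. Then Assumptions A–C hold. In $d=3$ one may take $s=0$, and in $d=2$ any $s>0$.

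*Example 2 (lattice phonons, $d=3$).* Let $\omega_j^2=m_{\rm ph}^2+\sum_i(2-2\cos q_i)$ with $m_{\rm ph}\in\{0,1\}$. Assumption A holds with $\alpha=1/6$ for all smooth $\phi_j$, with no restriction on their support.

**Theorem 1 (Diffusion).** *Suppose that Assumptions A, B, C hold. There is $\lambda_0>0$ such that, for $0<|\lambda|<\lambda_0$, there is $D^\star>0$ with*
$$\lim_{t\to\infty}\sum_x e^{|x|/\sqrt t}\,\Big|\mathbb P_t(x)-(4\pi D^\star t)^{-d/2}e^{-x^2/4D^\star t}\Big|=0$$
*for every finitely supported $\rho_{\rm S}$. In particular, the characteristic function and all moments of $X/\sqrt t$ converge to those of the Gaussian. Moreover $D^\star=\lambda^2D_Q+o(\lambda^2)$, where $D_Q>0$ is the diffusion constant of the Markov approximation.*

Set $\theta=\min(\alpha/2,1/4)$ in case (i), and $\theta=1/4$ in case (ii).

**Theorem 2 (Steady state).** *Under the same conditions, each bounded translation-invariant $A$ on $\mathscr H_{\rm S}$ has a limiting expectation $\langle A\rangle$, independent of $\rho_{\rm S}$, and*
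$$|\operatorname{Tr}[A\rho_{{\rm S},t}]-\langle A\rangle|\le C(\rho_{\rm S})\,\|A\|\,(1+\lambda^2t)^{-\theta}.$$

At equal temperatures, [1] also identifies the limit with the Gibbs state. We do not extend that identification.

### 2.4 Related work

**Diffusion.** Environments with exponentially decaying correlations are treated in [3, 4, 5], and scaling limits in, for example, [6, 7]. The idea of exploiting decay at low speeds is due to [2]. That paper needs exponential decay at low speeds and integrability on the light cone, hence $d\ge4$.

**Methods.** The Ward identity from unitarity is taken from [1], and goes back to the work on random environments in [8]. The reduction to scalar weights by a rank-one projection follows [9]. Irreducible diagrams, and their comparison with a random walk, belong to the lace expansion [10, 11, 12]. Power counting with clusters and scale-adapted spanning trees comes from constructive field theory [13, 14]. Formula (3.2) below defines Boolean cumulants [15].

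### 2.5 Strategy of proof

We first resum all field contractions that are short or lie outside the cone. The outcome is a chain of scalar kernels with exponential tails, which we call *beads*. During fast excursions of the particle the contractions are not absolutely summable with a useful bound, and we use unitarity instead (Section 7).

The remaining contractions are *lines* joining the beads. On a time scale $B$, each connected part of a diagram has an entropy factor $B$ from its position in time. The Ward identity alone returns $B^{-1/2}$. We recover the full factor $B^{-1}$ by looking at the edges that carry momentum larger than $B^{-1/2}$ (Section 6).

- If there are none, the Ward identity and reflection symmetry give $B^{-1}$.
- If they form a forest, momentum conservation fails at a leaf, which gives $B^{-1}$.
- If they contain a cycle, the duration of one line is constrained, which in case (i) gives $B^{-1}$. In case (ii), the decay of two edges of the cycle supplements the Ward identity.

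## 3 Expansion formalism

From now on time is measured in units of $\lambda^{-2}$. Outside the Appendix, $|x|$ is the $l^1$ norm of a lattice point. Constants $c,C$ depend only on the fixed data of the model. Constants $\bar C$ may also depend on the parameters $\ell$ and $C_*$ introduced below. None depends on $\lambda$, which is chosen last.

### 3.1 Dyson series

Let $\zeta^\lambda(x,u)=\lambda^{-2}\zeta(x,\lambda^{-2}u)$. By Wick's theorem, the reduced dynamics is an integral over finite sets of pairs. A pair has times $s<t$ and sites $y,x$. It inserts into the free particle evolution the maps
$$\rho\mapsto \zeta^\lambda(x-y,t-s)W_y\rho-\overline{\zeta^\lambda(x-y,t-s)}\,\rho W_y\ \text{ at time }s,\qquad \rho\mapsto-[W_x,\rho]\ \text{ at time }t .$$
Since $\zeta$ is bounded, the series converges absolutely on bounded time intervals. This justifies the rearrangements below.

Split
$$\zeta^\lambda=g+\zeta^\#,\qquad g(x,u)=\zeta^\lambda(x,u)\,1\big[u\ge1,\ |x|\le v\lambda^{-2}u\big].$$
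Pairs with kernel $g$ are *lines*, and pairs with kernel $\zeta^\#$ are *bonds*. Put $h_\lambda(u)=\sup_x|g(x,u)|$ and $\epsilon=C|\lambda|^{2\alpha}$. For $U\ge1$, Assumption A gives
$$\int_U^\infty h_\lambda\le\epsilon U^{-\alpha},\qquad\text{and in case (i)}\quad\sup_{u\ge U}h_\lambda(u)\le\epsilon U^{-1-\alpha}. \tag{3.1}$$

The ends of a line are its *legs*. The earlier leg is an *opening* leg, of one of the two kinds $\rho\mapsto W_y\rho$ and $\rho\mapsto-\rho W_y$. The later leg is the commutator and is called *closing*.

### 3.2 Beads

Let $\mu$ be the invariant law of the chain in Assumption C, viewed as a diagonal density matrix. Put
$$\mu_x=\mu\otimes|x\rangle\langle x|,\qquad \mathcal P\rho=\sum_x\operatorname{tr}\rho(x,x)\,\mu_x,\qquad \mathcal P^\perp=1-\mathcal P .$$
Unit intervals $[i-1,i]$ are *blocks*. The interior integers of an interval are its *cuts*.

Let $I$ be a run of consecutive blocks, with legs of given times and kinds at sites $y=(y_1,\dots,y_k)$. Evolve $\mu_x$ through $I$ with these legs inserted, summing over all bonds. If the result is $\rho$, set $K_I(x',x;y)=\operatorname{tr}\rho(x',x')$. The *bead* on $I$ is
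$$Y_I=\sum_S(-1)^{|S|}K_{I_{|S|}}\cdots K_{I_0}. \tag{3.2}$$
Here $S$ runs over sets of cuts, and $I_0,\dots,I_{|S|}$ are the resulting pieces. In the product, the exit $x'$ of each factor is identified with the entrance $x$ of the next and summed over. Möbius inversion gives
$$K_I=\sum_SY_{I_{|S|}}\cdots Y_{I_0}. \tag{3.3}$$
The variables $x',x,y_1,\dots,y_k$ are the *ports* of the bead. Beads are invariant under simultaneous translation, and simultaneous reflection, of all ports.

We also need boundary variants. To reach time $N-\sigma$, with $N\in\mathbb N$ and $\sigma\in[0,1)$, run the dynamics on $[\sigma,N]$. In the *initial* variant of $K_I$, the evolution starts at time $\sigma$ from the translate of $\rho_{\rm S}$ by $x$. In the *final* variant, $\operatorname{tr}\rho(x',x')$ is replaced by $\operatorname{tr}(A\rho)(x',x')$. In (3.2) and (3.3) these changes affect the first and last factor respectively.

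### 3.3 Ward identity from unitarity

**Lemma 3.1.** *If the latest leg of a bead, not a boundary variant, is closing, then $\sum_{x'}Y_I(x',x;y)=0$.*

*Proof.* Free evolution preserves the trace, and commutators are traceless. Thus $\sum_{x'}K_I$ equals $1$ if there are no legs, and $0$ if the latest leg is closing.

Let $I=[a,b]$, with the latest leg in $[m_0-1,m_0]$. By (3.3), $K_{[a,b]}=\sum_{a<m\le b}K_{[m,b]}Y_{[a,m]}$, with $K_{[b,b]}$ the identity. Summing over the exit gives
$$\sum_{m=m_0}^b\sum_{x'}Y_{[a,m]}(x',x;y)=0 .$$
This holds for every $b\ge m_0$, so each term vanishes. ∎

### 3.4 Irreducible diagrams and skeletons

A *diagram* is a sequence of consecutive beads whose legs are paired into lines. By (3.3), the sum of all diagrams on $[0,m]$ is the position law $Z_m$ at time $m$, started from $\mu_0$.

A diagram is *irreducible* if each boundary between two beads is crossed by a line. Let $F_t$ be the legless bead of duration $t$. Let $\Pi_t$ be the sum of irreducible diagrams of duration $t$ with at least one line.

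We multiply functions on $\mathbb Z^d$ by convolution, and identify a sequence $(f_t)$ with the formal series $\sum z^tf_t$. Then
$$Z=(1-F-\Pi)^{-1}. \tag{3.4}$$
These kernels are real and invariant under lattice symmetries. Call $\sum_xf(x)$ the *mass* of $f$. Since $Z_m$ and the legless $K_{[0,m]}$ have mass $1$, so does $F_1$. All other $F_t$, and all $\Pi_t$, have mass $0$.

Let $\Pi^\rho,\Pi^A,\Pi^{A\rho}$ be the sums of irreducible diagrams, legless ones included, with the initial variant, the final variant, or both. At time $N-\sigma$,
$$\mathbb P=(Z\Pi^\rho)_N,\qquad \operatorname{Tr}[A\rho]=\text{mass of }(\Pi^{A\rho}+\Pi^AZ\Pi^\rho)_N . \tag{3.5}$$

A run of beads is *closed* if no line leaves it. In an irreducible diagram, a proper closed run contains neither the first nor the last bead. The union of overlapping or adjacent closed runs is closed. We may therefore remove the maximal proper closed runs, which leaves a *skeleton*: a diagram without proper closed runs.

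Conversely, inserting arbitrary diagrams between the beads of a skeleton produces each irreducible diagram once. Thus $\Pi$ and its variants are sums over skeletons, in which consecutive beads are joined by a *gap* of duration $m\ge0$ with kernel $Z_m$.

### 3.5 Norms and decomposition into scales

For $\gamma\in(0,1]$, to be fixed in Proposition 4.1, let
$$\|f\|_s=\sum_x|f(x)|\,e^{\gamma|x|/\sqrt{s\vee1}} .$$
This norm is submultiplicative and decreases in $s$. Let $\nabla_i$ be the lattice differences. Moving mass to the origin along monotone paths, and summing a geometric series, gives
$$f=(\text{mass of }f)\,\delta_0+\sum_i\nabla_if^i,\qquad\|f^i\|_s\le C\sqrt{s\vee1}\,\|f\|_s . \tag{3.6}$$
If $f$ is even, each $f^i$ has mass $0$.

Fix a large integer $\ell\ge4$, chosen in Section 6.5, and put
$$B_j=\ell^{2j},\qquad P_j=e^{B_j\Delta},\qquad\psi_j=B_j\Delta P_j .$$
We use the standard heat kernel bound $\|\nabla^ne^{s\Delta}\|_B\le C_nB^{-n/2}$, valid for $B\ge1$ and $B/2\le s\le B$.

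For each $J\ge0$ there is a decomposition, with even kernels $R_j,R_j'$,
$$1=\sum_{j<J}\psi_j^6P_j^4R_j+P_J^2R_J',\qquad \|R_j\|_{B_j}+\|R_j'\|_{B_j/\ell^2}\le\bar C . \tag{3.7}$$
To obtain it, take $U=10(B_J-1)$ in Taylor's formula
$$1=\int_0^U\frac{s^5}{5!}\Delta^6e^{s\Delta}\,ds+\sum_{i\le5}\frac{(-U\Delta)^i}{i!}e^{U\Delta},$$
and split the integral at the points $10(B_j-1)$. Bounded negative times are harmless, because $\Delta$ is bounded.

## 4 Convergence to a Gaussian

### 4.1 Induction hypotheses

The input from the kinetic time scale is the following proposition, proved in Section 7. Write $\mathcal G_s(x)=(4\pi s)^{-d/2}e^{-x^2/4s}$.

**Proposition 4.1 (First scale).** *There is $\gamma>0$ such that the following holds for small $\lambda$.*

1. *A bead with $k$ legs satisfies*
$$\sum_{x',y}|Y_I(x',0;y)|\,e^{\gamma\operatorname{diam}\{0,x',y_1,\dots,y_k\}}\le C^{k+1}e^{-c|I|}.$$
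*The boundary variants obey the same bound with extra factors $C(\rho_{\rm S})$ and $\|A\|$, uniformly in $\sigma$.*

2. *For real $|\kappa|\le c$, the series $G=(1-F-\kappa z\Delta)^{-1}$ satisfies, for $b\ge1$,*
$$|\nabla^nG_b(x)|+b\,|\nabla^n(G_{b+1}-G_b)(x)|\le C_nb^{-(d+n)/2}e^{-2\gamma|x|/\sqrt b}.$$
*Also $b^{d/2}\sup_x|G_b-\mathcal G_{Db}|\to0$ as $b\to\infty$, where $D=D(\lambda,\kappa)\to D_Q>0$ as $\lambda,\kappa\to0$.*

Put $\eta=\alpha-\theta>0$ and $\delta=\min(\eta/8,\theta)$. Define
$$\xi_j(m)=1\quad(m\le B_j),\qquad\xi_j(m)=(m/B_j)^\theta\|\psi_j^4P_j^2Z_m\|_m\quad(m>B_j).$$

**Proposition 4.2 (Hypothesis for $Z$).** *There is $C_*$ such that, for small $\lambda$, all $N,j$ and all $m\le N$,*
$$\|Z_m\|_m\le C_*,\qquad\xi_j(m)\le C_*,\qquad\sum_{m\le N}\xi_j(m)\le C_*B_j . \tag{4.1}$$
*Moreover $Z=G\mathcal M$ for some $\kappa=O(\epsilon)$, with $\sum_a\|\mathcal M_a\|_a\le2$.*

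**Proposition 4.3 (Hypothesis for $\Pi$).** *For small $\lambda$ and all $N,j$,*
$$\sum_{B_j\le t\le N}(t/B_j)^\theta\,\|P_j^2\Pi_t\|_t\le\bar C\epsilon B_j^{-1-2\delta}. \tag{4.2}$$
*Each boundary variant satisfies $\sum_tt^\theta\|\Pi_t^\bullet\|_t\le\bar C$, with the extra factors of Proposition 4.1.*

The bounds (4.1) are trivial for $N=0$. Section 6 derives (4.2) at $N$ from (4.1) at $N-1$. Section 5 derives (4.1) at $N$ from (4.2) at $N$.

### 4.2 Proof of the main theorems

Put $\mathcal M'=\mathcal M\Pi^\rho$. The series $\sum_a\|\mathcal M_a'\|_a$ converges uniformly in $\sigma$. By (3.5), $\mathbb P=\sum_{a\le N}G_{N-a}\mathcal M_a'$. Since $\mathbb P$ and each $G_b$ have mass $1$, the masses of the $\mathcal M'_a$ with $a\le N$ sum to $1$. Hence (3.6) and Proposition 4.1(2) give
$$\|\mathbb P-G_N\|_N\le C\sum_{a\le N}\sqrt{a/N}\,\|\mathcal M_a'\|_a\longrightarrow0 .$$
Proposition 4.1(2) also gives $\|G_N-\mathcal G_{D(N-\sigma)}\|_N\to0$. Returning to the original time unit, with $\lambda_0<\gamma$, proves Theorem 1 with $D^\star=\lambda^2D$.

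For Theorem 2, let $\langle A\rangle$ be the sum of the masses of all $\Pi_a^A$. By (3.5), $\operatorname{Tr}[A\rho]$ is the mass of $\Pi_N^{A\rho}+\sum_{a<N}\Pi_a^A$. Proposition 4.3 bounds the difference by $C(\rho_{\rm S})\|A\|N^{-\theta}$. ∎

## 5 Induction step for $Z$

Assume (4.2) at $N$. In this section, replace $\Pi_t$ by $0$ for $t>N$. This does not change $Z_m$ for $m\le N$.

### 5.1 Renormalization of the diffusion constant

Apply (3.7) to $\Pi_t$, with the largest $J$ such that $B_J\le t$. Each term with $j<J$ contains a factor $B_j\Delta$. The last term is even and has mass $0$, so we may apply (3.6) to it twice. We obtain
$$\Pi_t=\sum_{i,i'}\nabla_i\nabla_{i'}\Pi_t^{ii'},\qquad\pi_t:=\sum_{i,i'}\|\Pi_t^{ii'}\|_t\le\bar C\sum_{j:\,B_j\le t}B_j\|P_j^2\Pi_t\|_t .$$
Since $t^\delta\le B_j^\delta(t/B_j)^\theta$, (4.2) implies
$$\sum_tt^\delta\pi_t\le\bar C\epsilon . \tag{5.1}$$

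Let $\kappa_t=\frac1{2d}\sum_xx^2\Pi_t(x)$, so that $|\kappa_t|\le C\pi_t$. By lattice symmetry, the moments of $\Pi_t-\kappa_t\Delta$ vanish up to order two. Applying (3.6) to $\Pi_t^{ii'}$ therefore writes $\Pi_t-\kappa_t\Delta$ as a sum of third differences of kernels with norm at most $C\sqrt t\,\pi_t$.

Define $G$ with $\kappa=\sum_t\kappa_t$, and put $\mathcal N=G(\Pi-\kappa z\Delta)$. With $G_b=0$ for $b<0$,
$$\mathcal N_a=\sum_t\big(G_{a-t}\Pi_t-\kappa_t\Delta G_{a-1}\big).$$
By Proposition 4.1(2), the $\|\cdot\|_a$ norm of the summand is at most
$$C\pi_t\Big(\frac{1[a\ge t]}{1+|a-t|}+\frac1a\Big)\quad(1\le a\le2t),\qquad C\pi_t\Big(\frac{t^{1/2}}{a^{3/2}}+\frac t{a^2}\Big)\quad(a>2t).$$
Thus $\sum_a\|\mathcal N_a\|_a\le C\sum_t\pi_t\log(2t)\le\bar C\epsilon$. For small $\lambda$, the series $\mathcal M=\sum_{n\ge0}\mathcal N^n$ satisfies $\sum_a\|\mathcal M_a\|_a\le2$. By (3.4), $Z=G\mathcal M$, and hence $\|Z_m\|_m\le C$.

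### 5.2 Bounds on $\xi_j$

Fix $j$ and write $B=B_j$. The norm
$$[f]=\sum_t(1+t/B)^\theta\|f_t\|_{B\vee t}$$
is submultiplicative. Proposition 4.1(2) gives
$$\|\psi_j^2G_b\|_{B\vee b}\le C(1+b/B)^{-2}, \tag{5.2}$$
so $[\psi_j^2G]\le CB$.

Next, $[P_j^2(\Pi-\kappa z\Delta)]\le\bar C\epsilon/B$. Here we use (4.2) for $t\ge B$, and (5.1) for $t<B$ and for the counterterm. Therefore $[\psi_j^2P_j^2\mathcal N]\le\bar C\epsilon$.

The weight $(1+t/B)^\theta$ is subadditive. In $\mathcal N^n$ we may thus put it on one factor at a time, and put $\psi_j^2P_j^2$ on that same factor. This gives $[\psi_j^2P_j^2\mathcal N^n]\le n(\bar C\epsilon)^n$ for $n\ge1$. Hence $[\psi_j^2P_j^2\mathcal M]\le C$ for small $\lambda$.

Since $\psi_j^4P_j^2Z=(\psi_j^2G)(\psi_j^2P_j^2\mathcal M)$, (5.2) now gives $\xi_j(m)\le C$ and $\sum_m\xi_j(m)\le CB$. These constants do not depend on $C_*$, so they determine $C_*$ and prove (4.1).

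Once the induction is complete, the same argument with $N=\infty$ gives the last claim of Proposition 4.2. ∎

## 6 Induction step for $\Pi$

Assume (4.1) at $N-1$. We prove (4.2) for a fixed index $j_0$. Consider a skeleton with $k\ge1$ lines and duration $t\in[B_{j_0},N]$. Let $t_{\rm b}$ be the total duration of its beads. Each bead has a leg, so there are at most $2k$ beads.

### 6.1 Scales and clusters

The gaps and lines are the *edges*. For a gap $e$ of duration $m_e$, let $J_e\ge0$ be the smallest integer with $m_e\le B_{J_e}$. For a line $e$, let $J_e$ be the largest such index among the gaps between its legs, or $0$ if there are none. Its duration then satisfies
$$u_e\ge\max(1,B_{J_e}/\ell^2). \tag{6.1}$$
Put $J=\max_eJ_e$.

Insert (3.7), with top index $J_e$, into each edge. The terms are labelled by $j_e\in\{0,\dots,J_e\}$. Factor each term into a middle kernel and two equal end kernels. The end kernels are $\psi_{j_e}P_{j_e}$ if $j_e<J_e$, and $P_{J_e}$ if $j_e=J_e$. The middle kernel $f_e$ then obeys
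$$\sup|f_e|\le\bar Ch_\lambda(u_e)\ \text{ for a line},\qquad\|f_e\|_{m_e}\le\bar C(B_{j_e}/B_{J_e})^\theta\xi_{j_e}(m_e)\ \text{ for a gap}. \tag{6.2}$$

Fix the labels. At scale $j$, an edge is *long* if $j<J_e$. A long edge is *smooth* if $j<j_e$, and *rough* otherwise. The long gaps divide the beads into *clusters*. A line is long exactly when it joins two different clusters.

Let $k_j$ be the number of long lines. For $j<J$ there are at least two clusters. Each meets a long line, because a skeleton has no proper closed run. So there are at most $2k_j$ clusters, and
$$J\le\sum_{j<J}k_j,\qquad\sum_eJ_e\le3\sum_{j<J}k_j . \tag{6.3}$$

### 6.2 Sum over positions

For a translation-invariant function $K$ of $p\ge2$ ports, let $\|K\|_B=\sum_x|K(x)|e^{\gamma\operatorname{diam}(x)/\sqrt B}$, with one port fixed at the origin.

**Lemma 6.1.** *Let $K'$ be obtained by convolving some ports of $K$, called smooth, with $e^{(B_{j+1}-B_j)\Delta}$. Then*
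$$\|K'\|_{B_{j+1}}\le C_0^p\,\ell^{-n}\|K\|_{B_j},$$
*with $C_0$ independent of $\ell$. One may always take $n=0$. One may take $n=1$ if the sum of $K$ over some smooth port vanishes identically. One may take $n=2$ if $K$ is even, has total mass $0$, and at most one port is not smooth.*

*Proof.* Write $K'=\sum_xK(x)\nu_x$. Here $\nu_x$ is the smoothed point mass at the configuration $x$, taken modulo translations. The heat kernel bound gives
$$\|\nabla^n\nu_x\|_{B_{j+1}}\le C^pB_{j+1}^{-n/2}e^{\gamma\operatorname{diam}(x)/\sqrt{B_{j+1}}},\qquad n\le2,$$
for differences in the smooth ports. This settles $n=0$.

For $n=1$, fix a port other than the distinguished one at $0$. Subtract from $\nu_x$ its value with the distinguished port moved to $0$. The subtracted term sums to zero against $K$.

For $n=2$, fix the non-smooth port at $0$, or any port if all are smooth. Subtract the first-order discrete Taylor polynomial of $\nu_x$ at $x=0$. It also sums to zero, since $K$ is even and has mass $0$.

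In both cases the remainder is a sum of at most $C(p\operatorname{diam}x)^n$ differences of order $n$, at configurations of diameter at most $2\operatorname{diam}x+2$. Finally, $\ell\ge4$ implies $(r/\ell)^ne^{2\gamma r/\ell}\le C\ell^{-n}e^{\gamma r}$ for $r\ge0$. ∎

Define the kernel of a cluster at scale $j$ as follows. Multiply its beads and internal edges, and sum over the internal ports. Convolve the port of each smooth edge with $P_j$, and the port of each rough edge with $\psi_{j_e}P_{j_e}$. The entrance and exit of the whole skeleton are the *outer* ports. Convolve them with $P_{\min(j,j_0)}$, and call them smooth if $j<j_0$.

We measure this kernel in $\|\cdot\|_{\min(B_j,t)}$. It is even, unless it contains a boundary bead.

To pass from scale $j$ to $j+1$, do the following.

1. Apply Lemma 6.1 to each cluster. Let $n_j$ be the sum, over clusters, of the best available exponents $n$. The clusters have at most $6k_j$ ports altogether.
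2. Apply $\psi_{j+1}$ to the ports of edges that become rough. This happens at most once per port.
3. Join the clusters by the middle kernels of the edges with $J_e=j+1$, using (6.2). The diameter of a joined configuration is at most the sum of the diameters and the gap displacements. The weights match because $m_e\le\min(B_{j+1},t)$.

At scale $0$ we start from Proposition 4.1(1), and perform the initial convolutions and joins at a cost $\bar C^k$. We can have $B_{j+1}>t$ only in the last step. There we bound each convolution by $\bar C$, and inserting $\ell^{-n_j}$ costs another $\bar C^k$.

At scale $J$ a single cluster remains. If $j_0>J$, the remaining convolutions cost a constant, since $B_{j_0}\le t$. So the amplitude $\mathsf a$ of the labelled skeleton satisfies
$$\|P_{j_0}^2\mathsf a\|_t\le\bar C^ke^{-ct_{\rm b}}\prod_{\rm lines}h_\lambda(u_e)\prod_{\rm gaps}\Big(\frac{B_{j_e}}{B_{J_e}}\Big)^\theta\xi_{j_e}(m_e)\prod_{j<J}C_0^{6k_j}\ell^{-n_j}. \tag{6.4}$$

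### 6.3 A spanning tree

Two legs that are consecutive in time form a *link*. Its *level* is $0$ if both lie in one bead, and $j_e$ if they are separated by a gap $e$.

Let $\Gamma_j$ be the graph on the legs formed by all lines and all links of level at most $j$. Let $c_j$ be its number of components. A component is a union of clusters, joined by long lines and rough gaps. For $j<J$ it contains at least two clusters and at least one long line. Its *rough graph* is the multigraph formed by its clusters and rough edges.

Start with the forest of all lines. At each stage $j=0,\dots,J$, first add links of level at most $j$ until the forest has the same components as $\Gamma_j$. In case (ii) nothing more is done.

In case (i), consider each component whose rough graph has a cycle, and which contains no previously dropped line that is still long. The cycle contains a line, because the gaps form a path. *Drop* that line from the forest and set $i_e=j$.

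The cycle lifts to a cycle in $\Gamma_j$ made of links and long lines. Its other lines are all in the forest. Hence one of its links reconnects the two pieces, and we add that link.

The result is a spanning tree. A link of level greater than $j$ can only be added after stage $j$. The number of such links is therefore at most
$$c_j-1+\#\{\text{dropped }e:\ i_e>j\}. \tag{6.5}$$
Define
$$V=\prod_{\text{tree links}}B_{\rm level}\prod_{\rm lines}B_{J_e}^{-\alpha}\prod_{\text{dropped lines}}B_{J_e}^{-1}.$$

### 6.4 Power counting

**Lemma 6.2.** *With $j_1=\min(j_0,J)$,*
$$V\prod_{\rm gaps}\Big(\frac{B_{j_e}}{B_{J_e}}\Big)^\theta\prod_{j<J}\ell^{-n_j}\le B_{j_1}^{-1}\Big(\frac{B_{j_1}}{B_J}\Big)^\theta\prod_{j<J}\ell^{-2\eta k_j}.$$

*Proof.* By (6.5), the left side is at most
$$\prod_{j<J}\ \ell^{-2}\prod_{\text{components of }\Gamma_j}\ell^{\,2-2\alpha k'-2\theta r'-2d'-n'} .$$
For a given component, $k'\ge1$ counts its long lines and $r'$ its rough gaps. The number $d'$ counts its dropped lines with $i_e\le j<J_e$, and $n'$ is its contribution to $n_j$.

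If $j\ge j_0$, call the component containing the last bead *exempt*. Its exponent is at most $2-2\theta-2\eta k'$. It remains to show that every other component has exponent at most $-2\eta k'$.

Consider the latest cluster of such a component. It is not the first cluster of the skeleton, and its exit is smooth. No line joins it to a later cluster, so its latest leg is closing. By Lemma 3.1, the sum of its kernel over the exit vanishes. There are three possibilities.

*The rough graph has no edges.* All ports of the latest cluster are smooth. Its kernel is even and has mass $0$, so $n'\ge2$.

*The rough graph is a forest with at least one edge.* It has at least two leaves. Choose one that is not the first cluster of the skeleton. If $j<j_0$, the outer ports are smooth. If $j\ge j_0$, this leaf has no outer port. So it has exactly one non-smooth port. That port has been convolved with some $\psi_i$, which has mass $0$. Again $n'\ge2$.

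*The rough graph has a cycle.* In case (i), $d'\ge1$ by construction. In case (ii), the latest cluster gives $n'\ge1$, and the cycle gives $k'+r'\ge2$. Since $\theta=1/4$, the exponent is at most
$$1-2\theta(k'+r')-2\eta k'\le-2\eta k' .\qquad∎$$

### 6.5 Sum over times and labels

Fix $\ell$ so that $C_0^6\le\ell^{\eta/2}$. Since $B_{j_0}\le t\le2t_{\rm b}B_J$,
$$(t/B_{j_0})^\theta B_{j_0}^{1+2\delta}\cdot B_{j_1}^{-1}(B_{j_1}/B_J)^\theta\le(1+t/B_J)^2B_J^{2\delta}\le9t_{\rm b}^2\,\ell^{\eta J/2}.$$
Combining this with (6.3), (6.4) and Lemma 6.2, and decreasing $c$, we get
$$(t/B_{j_0})^\theta B_{j_0}^{1+2\delta}\|P_{j_0}^2\mathsf a\|_t\le\frac{\bar C^k}{V}\prod_e\ell^{-\eta J_e/3}\ \Big\{e^{-ct_{\rm b}}\prod_{\rm lines}h_\lambda(u_e)\prod_{\rm gaps}\xi_{j_e}(m_e)\Big\}. \tag{6.6}$$

The *type* of a labelled skeleton records:

- the abstract spanning tree, rooted at the first leg, with each edge marked as a line or a link and oriented in time;
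- the kind of each leg, whether a gap follows it, and if so the labels $(j_e,J_e)$ of that gap;
- the dropped lines, as pairs of vertices, with their stages $i_e$;
- the labels $(j_e,J_e)$ of all lines.

The factor in front of the braces in (6.6) depends only on the type. A skeleton of a given type is determined by its leg times and bead endpoints.

**Sum over times.** First sum the braces over the bead endpoints. A link of duration $u$ is left with a factor $e^{-cu}$ if it lies in one bead. If it crosses a gap $e$, the factor is at most
$$C\sum_{m<N}\xi_{j_e}(m)e^{-c|u-m|}.$$
By (4.1), each link factor has supremum at most $\bar C$ and integral at most $\bar CB_{\rm level}$. The time $s$ of the first leg carries a factor $e^{-cs}$.

Bound the links outside the tree, and the dropped lines, by their suprema. Then integrate the leg times along the tree. By (3.1) and (6.1), the result is at most $(\bar C\epsilon)^kV$.

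**Sum over types.** We show that $\sum_{\rm types}\prod_e\ell^{-\eta J_e/3}\le\bar C^k$. The tree has $2k$ vertices, of degree at most three, so there are at most $C^k$ marked shapes. The labels of each gap and each tree line sum to at most $\bar C$. For a line dropped at stage $i$, we have $J_e>i$, and its labels sum to at most $\bar C\ell^{-\eta i/6}$.

Choose the dropped lines in decreasing order of stage. At stage $i$, the components of $\Gamma_i$ are already known. Indeed, they are the components formed by the tree links of level at most $i$, the tree lines, and the lines dropped after stage $i$. At most one line is dropped in each. If the components have $p_1,p_2,\dots$ legs, stage $i$ contributes at most
$$\prod_a\big(1+\bar Cp_a^2\ell^{-\eta i/6}\big)\le\exp\big(\bar Ck\,\ell^{-\eta i/12}\big),$$
because $1+x^2\le e^x$ for $x\ge0$. The product over $i$ is at most $\bar C^k$.

The sum of (6.6) over all labelled skeletons is therefore at most $\sum_{k\ge1}(\bar C\epsilon)^k$. This proves (4.2).

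**Boundary variants.** Take $j_0=0$. The proof of Lemma 6.2 then uses no cancellation in the first or last cluster, so it applies unchanged. Legless boundary beads are bounded by Proposition 4.1(1). Finally, $P_0^{-1}=e^{-\Delta}$ has bounded norm. This completes Proposition 4.3. ∎

## 7 Estimates on the first scale

### 7.1 Paths and a bound from unitarity

A map on density matrices is a kernel in $\mathbf x=(x_L,x_R)$, with values in maps on spin matrices. We use the submultiplicative norms
$$|\!|\!|\mathcal K|\!|\!|_\gamma=\sup_{\mathbf x}\sum_{\mathbf x'}\|\mathcal K(\mathbf x',\mathbf x)\|e^{\gamma|\mathbf x'-\mathbf x|}.$$
Expanding in the hopping term $im_{\rm p}^{-1}[\Delta,\cdot\,]$ gives an integral over nearest-neighbour paths $\mathbf x(\cdot)$. The paths with $n$ hops in one block have total absolute weight at most $C^n/n!$.

**Lemma 7.1.** *Fix a path on a set $\mathcal A$ of blocks, and a partition of $\mathcal A$ into classes. Insert maps $\mathcal O_1,\dots,\mathcal O_n$ on spin matrices at given times. The sum over all configurations of bonds, each with both ends in one class, has norm at most $C^{|\mathcal A|+n+1}\prod_i\|\mathcal O_i\|$.*

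*Proof.* First replace $\zeta^\#$ by $\zeta^\lambda$, and give each class its own copy of the field. Write each $\mathcal O_i$ as a sum of a bounded number of maps $\rho\mapsto E\rho E'$. In finite volume, each resulting term is $\operatorname{Tr}_{\rm E}[U_L(\rho\otimes\rho_{\rm E})U_R]$, where $U_L,U_R$ are products of unitaries and these matrices. The bound follows. It passes to infinite volume by convergence of the Dyson series.

Now write $\zeta^\#=\zeta^\lambda-g$ and expand in $g$. Each $g$-pair adds two bounded insertions. The total cost is $\exp(C|\mathcal A|\int h_\lambda)$. ∎

### 7.2 The weak-coupling limit

Let $Q=im_{\rm p}^{-1}[\Delta,\cdot\,]+M$ be the Davies generator. The map $M$ acts at each $\mathbf x$ separately. Put $r=x_L-x_R$ and $w(e)=\sum_{e'}|W_{e'e}|^2\zeta_{e'-e}(0)>0$. On diagonal spin matrices,
$$(Mf)(e')=\sum_e|W_{e'e}|^2\zeta_{e'-e}(r)f(e)-w(e')f(e').$$
An off-diagonal entry $(e,e')$ is multiplied by a number with real part $-\frac12(w(e)+w(e'))$. Put $T=e^Q$ and $\mathcal U=e^{-i\lambda^{-2}[H_{\rm spin},\,\cdot\,]}$. The map $\mathcal U$ commutes with $Q$ and $\mathcal P$.

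**Lemma 7.2.** *For fixed $m$, the sum over all bonds on $[0,m]$, without legs, differs from $\mathcal U^mT^m$ by $o(1)$ in $|\!|\!|\cdot|\!|\!|_1$ as $\lambda\to0$.*

*Proof.* This is Davies' argument [6]. By Lemma 7.1 it suffices to treat a fixed number $n$ of hops. On such paths, the integrated absolute weight of a bond is bounded uniformly in $\lambda$, by Assumption A.2. Bonds longer than $\lambda^2\tau$ contribute at most $Cm\varrho(n,\tau)$ to it. So we may fix the number of bonds and restrict their lengths to $\lambda^2\tau$, letting $\tau\to\infty$ at the end.

Configurations with a hop or another bond end inside a bond now have weight $O(\lambda^2)$. Up to this error, each bond becomes a single insertion, integrated over its length. Decompose the intervening spin evolutions into Bohr frequencies. By the Riemann–Lebesgue lemma, only the part of each insertion that commutes with $[H_{\rm spin},\cdot\,]$ survives.

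As $\tau\to\infty$, this part tends to $M$. Here we use the nondegeneracy in Assumption C, $\zeta_0=0$, and $\overline{\zeta(x,t)}=\zeta(x,-t)$. All estimates are uniform in $\mathbf x$. ∎

### 7.3 Analysis of the semigroup

Equip spin matrices with the scalar product in which the matrix units are orthogonal and $|e\rangle\langle e|$ has squared norm $1/\mu(e)$. Take the Fourier transform in $x_R$ at fixed $r$. Then $Q$ becomes a family $Q(p)$, $p\in[-\pi,\pi]^d$, acting on square-summable matrix-valued functions of $r$. The map $\mathcal P$ becomes the orthogonal projection onto the unit vector $\Omega=\mu\,\delta_{r,0}$.

**Lemma 7.3.** *For real $p$,*
$$\|\varphi\|^2-\|T(p)\varphi\|^2\ge c\big(\|\mathcal P^\perp\varphi\|^2+p^2\|\varphi\|^2\big).$$

*Proof.* Each $\zeta_\varepsilon$ is positive definite in $r$. If $|\zeta_\varepsilon(r)|=\zeta_\varepsilon(0)>0$ for some $r\ne0$, the same holds for all multiples of $r$, contradicting decay. Hence $|\zeta_\varepsilon(r)|\le(1-c)\zeta_\varepsilon(0)$ for all $r\ne0$.

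By Cauchy–Schwarz and stationarity of $\mu$, it follows that $\operatorname{Re}M\le-c$ for $r\ne0$. At $r=0$, on diagonal matrices, $-\operatorname{Re}M$ is the Dirichlet form of an irreducible chain. The off-diagonal entries are damped, and the hopping term is anti-self-adjoint. Therefore $\operatorname{Re}Q(p)\le-c\mathcal P^\perp$.

Write $e^{sQ(p)}\varphi=a_s\Omega+y_s$ with $y_s\perp\Omega$. The left side of the claim is then at least $c\int_0^1\|y_s\|^2ds$.

The vector $b=Q(p)\Omega$ is orthogonal to $\Omega$, and $\|b\|^2=2m_{\rm p}^{-2}\sum_i|1-e^{ip_i}|^2\ge cp^2$. We have
$$y'=\mathcal P^\perp Q(p)y+ab,\qquad a'=\langle\Omega,Q(p)y\rangle,$$
so $\|y''\|\le C(\|y\|+\|y'\|)$. Taylor expansion on a short fixed interval gives
$$\int_0^1\|y_s\|^2ds\ge c(\|y_0\|^2+\|y_0'\|^2)\ge c'(\|y_0\|^2+p^2|a_0|^2).\qquad∎$$

By Lemma 7.3, the kernel of $(\mathcal P^\perp T\mathcal P^\perp)^m$ is bounded by $Ce^{-cm}$. It is also bounded by $C^me^{-|\mathbf x'-\mathbf x|}$. Interpolating gives exponential decay in $|\!|\!|\cdot|\!|\!|_\gamma$ for small $\gamma$.

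Let $T_R$ be the sum over all bonds in one block, restricted to paths with at most $R$ hops. By Lemmas 7.1 and 7.2, $|\!|\!|T_R-\mathcal UT|\!|\!|_1$ is small for large $R$ and small $\lambda$. Expanding in this difference gives, uniformly in such $R$ and $\lambda$,
$$|\!|\!|(\mathcal P^\perp T_R\mathcal P^\perp)^m|\!|\!|_\gamma\le Ce^{-cm}. \tag{7.1}$$

### 7.4 Proof of Proposition 4.1(1)

In the term $S$ of (3.2), $\mathcal P$ is inserted at each cut in $S$, and bonds crossing these cuts are forbidden. Fix a large $R$. The constants below do not depend on $R$.

**Fast runs.** Let $n_i$ be the number of hops in block $i$ if that number exceeds $R$, and $0$ otherwise. Fix $(n_i)$. Call a run of blocks *fast* if the average of $n_i$ over it exceeds $R$. Let $\mathcal B$ be the union of the fast runs. A subcover with overlap at most two shows that
$$|\mathcal B|\le\tfrac2R\sum_in_i .$$
A run containing a block outside $\mathcal B$ is not fast. It therefore has at most $2R$ hops per block on average.

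**Sum over cuts.** Call a cut *slow* if one of its two neighbouring blocks is outside $\mathcal B$. Suppose $\mathcal P$ is inserted at a slow cut, so that $x_L=x_R$ there. A bond of length $u\ge1$ across that cut joins sites at distance at most $2R(u+2)\le v\lambda^{-2}u$, for small $\lambda$. Its kernel $\zeta^\#$ therefore vanishes.

So at slow cuts, only bonds of length less than $1$ need to be forbidden. Summing over whether a slow cut belongs to $S$ produces $\mathcal P^\perp$ if no such bond crosses it, and the identity otherwise. We fix the choices at the other cuts, at a cost $2^{|\mathcal B|}$.

**Marked blocks.** Call a bond *weak* if its ends lie in different blocks, not both in $\mathcal B$. Mark the first and last blocks, the blocks with legs, and the blocks in $\mathcal B$. Mark also the set $\mathcal A'$ of the other blocks that contain an end of a weak bond. Fix $\mathcal A'$, and let $\mathcal A$ be the set of all marked blocks. Then
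$$|\mathcal A|\le k+2+|\mathcal B|+|\mathcal A'| .$$

A maximal run of $m$ unmarked blocks contributes $(\mathcal P^\perp T_R\mathcal P^\perp)^m$. This kernel has range at most $Rm$ and obeys (7.1). Now fix the path in the marked blocks. We may assume that the kernels between them are nonzero.

**Weak bonds.** We claim that the integrated absolute weight of one weak bond with ends in $\mathcal A$ is at most $\varsigma|\mathcal A|$, where $\varsigma\to0$ as $\lambda\to0$ at fixed $R$.

A weak bond shorter than $\lambda^2\tau$ must straddle a cut. Such bonds contribute at most $C\lambda^2\tau^2|\mathcal A|$.

For a longer weak bond, integrate first over an end outside $\mathcal B$. On marked blocks outside $\mathcal B$, the path satisfies
$$|\mathbf x(s)-\mathbf x(s')|\le2R(|s-s'|+2).$$
If $2R\lambda^2\le1/\tau$, this integral is at most $C\varrho(4R,\tau)$. Taking $\tau$ large and then $\lambda$ small proves the claim.

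**Summation.** Given the weak bonds, Lemma 7.1 bounds the sum over the other bonds in $\mathcal A$. The classes are the single marked blocks outside $\mathcal B$, and the parts into which the fixed cuts of $S$ divide $\mathcal B$. The insertions are the legs, the ends of weak bonds, the projections, and the kernels of the unmarked runs.

There are at least $|\mathcal A'|/2$ weak bonds. They contribute at most
$$\sum_{n\ge|\mathcal A'|/2}\frac{(C\varsigma|\mathcal A|)^n}{n!}\le\varsigma^{|\mathcal A'|/2}e^{C|\mathcal A|}.$$
The diameter of the set of ports is at most the number of hops in marked blocks plus the displacements of the unmarked runs. Summing over the paths, then over $(n_i)$ and $\mathcal A'$, we bound the weighted norm of $Y_I$ by
$$C^{k+1}e^{-c|I|}\Big(1+C\sqrt\varsigma+\sum_{n>R}\frac{C^n}{n!}\Big)^{|I|}.$$
Choose $R$ large and then $\lambda$ small. The boundary variants change only the first and last blocks, which are marked, and give the stated extra factors. ∎

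### 7.5 Proof of Proposition 4.1(2)

By part 1, $\hat F(p,z)=\sum_{t,x}z^te^{ipx}F_t(x)$ is analytic and uniformly bounded for $|z|\le e^c$ and $|\operatorname{Im}p|\le c$. Also $\hat F(0,z)=z$. By Lemma 7.2 and dominated convergence, $\hat F$ tends uniformly, as $\lambda\to0$, to
$$\hat F^Q(p,z)=\langle\Omega,zT(p)\varphi\rangle,\qquad\varphi=(1-z\mathcal P^\perp T(p))^{-1}\Omega .$$
Here $\mathcal P\varphi=\Omega$ and $\mathcal P^\perp\varphi=z\mathcal P^\perp T(p)\varphi$. For real $p$ and $|z|\le1$, Lemma 7.3 gives
$$1-|\hat F^Q(p,z)|^2=\|\varphi\|^2-\|zT(p)\varphi\|^2\ge cp^2 . \tag{7.2}$$

By compactness and Rouché's theorem, there is $r_0>1$ such that the following holds for small $\lambda$, $\kappa$ and $\operatorname{Im}p$. For $p$ near $0$, the function $1-\hat F-\kappa z\hat\Delta$ has an analytic simple zero $z=e^{f(p)}$ near $1$. It has no other zero in $|z|\le r_0$, for any $p$.

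Lattice symmetry gives $f(p)=Dp^2+O(|p|^4)$ with $D$ real. As $\lambda,\kappa\to0$, $D$ tends to its value $D_Q$ for the Markov semigroup. Since $\hat F^Q(p,1)=1-D_Qp^2+O(|p|^4)$, (7.2) shows that $D_Q>0$.

The residue theorem now gives
$$\hat G_b(p)=a(p)e^{-bf(p)}+O(e^{-cb}),\qquad a(0)=1,$$
for $p$ near $0$, and $\hat G_b(p)=O(e^{-cb})$ in the rest of a complex strip. Near $0$ we have $\operatorname{Re}f\ge c|\operatorname{Re}p|^2-C|\operatorname{Im}p|^2$ and $|f|\le C|p|^2$.

Decrease $\gamma$ if necessary, and shift the Fourier contours to $\operatorname{Im}p_i=\pm2\gamma/\sqrt b$. This gives the pointwise bounds. Rescaling $p$ by $\sqrt b$ and using dominated convergence gives the Gaussian limit. ∎

## Appendix: The examples

Here $|x|$ is the Euclidean norm; Assumption A does not depend on this choice.

**Example 1.** Take $\alpha=\min(d+s-2,1/4)$. The amplitude in $\zeta$ is a symbol of order $s-1$ at $q=0$. Split it smoothly into dyadic shells $|q|\sim\nu$.

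The Fourier transform of the unit sphere has the form $\sum_\pm e^{\pm ir}a_\pm(r)$, with symbols $a_\pm$ of order $-(d-1)/2\le-1/2$. Integrating by parts in $|q|$, we bound a shell, for $t\ge1$ and any $n$, by
$$C_n\,\nu^{1+\alpha}(1+\nu|x|)^{-1/2}\big(1+\nu\big|t-|x|\big|\big)^{-n}.$$
Use $1+\nu t\le(1+\nu|x|)(1+\nu|t-|x||)$ and sum over $\nu$. This gives
$$|\zeta(x,t)|\le Ct^{-1/2}\big(1+\big|t-|x|\big|\big)^{-1/2-\alpha}.$$
Assumption A.1(i) follows with $v=1/2$.

For a path in the definition of $\varrho(R,\tau)$, with $\tau\ge2$, the quantity $t-|y(t)|$ spends time at most $2(R+1)$ in any unit interval. The second factor above is therefore bounded in $L^a(E)$ for some $a<2$. The first factor tends to $0$ in the dual space on $[\tau,\infty)$. Hölder's inequality gives A.2.

Assumption B is clear. For $\varepsilon\neq0$ with $\chi(|\varepsilon|)>0$, $\zeta_\varepsilon$ is a positive multiple of the Fourier transform of a sphere. Also $\zeta_\varepsilon=O(|\varepsilon|^{d+s-2})$ as $\varepsilon\to0$. This gives Assumption C.

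**Example 2.** We use two published estimates on $\mathbb Z^3$:
$$\sup_x\Big|\int_{\mathbb T^3}e^{i(qx-t\omega)}dq\Big|\le C(1+|t|)^{-7/6}\qquad(m_{\rm ph}=1,\ \text{[17, Theorem 1]}),$$
$$\sup_x\Big|\int_{\mathbb T^3}e^{iqx}\frac{\sin t\omega}{\omega}\,dq\Big|\le C(1+|t|)^{-7/6}\qquad(m_{\rm ph}=0,\ \text{[16]}).$$
A smooth amplitude amounts to convolution with an $l^1$ kernel, so the first estimate settles $m_{\rm ph}=1$.

For $m_{\rm ph}=0$, split the amplitude smoothly at $|q|\sim\nu_0$, with $\nu_0$ small. The outer part is $O(t^{-7/6})$ by the second estimate, because
$$2\sin(\omega/2)\cos t\omega=\sin(t+\tfrac12)\omega-\sin(t-\tfrac12)\omega .$$

On an inner shell $|q|\sim\nu$, the rescaled phase $\omega(\nu q)/\nu$ is smoothly close to $|q|$, whose Hessian has rank two. Stationary phase bounds the shell by $C\nu^2(1+\nu t)^{-1}$. Unless $t/2\le|x|\le2t$, the phase is nonstationary, and the exponent $-1$ improves to $-3$. So the inner part is at most $C\nu_0/t$ in that region, and at most $Ct^{-2}$ outside it. This proves A.1(i).

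For $\tau\ge\max(4,R)$, the times at which $t/2\le|y(t)|\le2t$ lie in an interval $[t_1,12t_1]$. Hence $\limsup_{\tau\to\infty}\varrho(R,\tau)\le C\nu_0$. Letting $\nu_0\to0$ proves A.2.
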